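# Euclidean TSP and Steiner Tree in One Pass and Polylogarithmic Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed dimension and every fixed ε > 0, the length of an optimal travelling salesman tour of a point set in $[\Delta]^d$ can be estimated within a factor 1 ± ε, in one pass over a stream of insertions and deletions, using polylog Δ bits. The same holds for Steiner tree. This answers a question of Sohler, who asked for any factor below 2 for TSP in the plane, and a question of Czumaj, Jiang, Krauthgamer and Veselý.

## 1. Introduction

In a dynamic geometric stream [I], points of $[\Delta]^d$ are inserted and deleted. Multiplicities are nonnegative and at most $\Delta^{O(1)}$. Let $P$ be the set of points present at the end. The dimension $d\ge2$ is fixed, and constants in $O(\cdot)$ may depend on it.

**Previous results.** Frahling, Indyk and Sohler [FIS] estimate the weight of a minimum spanning tree (MST) within 1 ± ε in $(\varepsilon^{-1}\log\Delta)^{O(1)}$ space. This gives a factor 2 + ε for TSP. For Steiner tree in the plane it gives $\alpha_2+\varepsilon$, where $\alpha_2\ge2/\sqrt3$ is the Steiner ratio.

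Sohler [S] asked whether TSP in the plane admits any factor below 2 in polylogarithmic space. Czumaj, Jiang, Krauthgamer and Veselý [CJKV] extended the factor $\alpha_2+\varepsilon$ to Steiner forest. They call a factor 1 + ε for TSP and Steiner tree "a major outstanding question". To my knowledge these factors have not been improved. The recent factor below 2 for metric TSP [AB] is in a different model and uses polynomially many distance queries.

**New results.** Each algorithm below makes one pass, maintains a linear sketch, and succeeds with probability at least 2/3.

**Theorem 1.** The optimal tour length of $P$ can be estimated within 1 ± ε using $(\varepsilon^{-1}\log\Delta)^{O(\varepsilon^{-2}\log^2(1/\varepsilon))}$ bits.

**Theorem 2.** The length $\mathrm{St}(P)$ of a minimum Euclidean Steiner tree can be estimated within 1 ± ε using $2^{O(1/\varepsilon^2)}\log^{O(1)}\Delta$ bits. The same holds for Steiner forest with $c$ colour classes, with an extra factor $O(c^2)$ in space.

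The space bounds include the random seeds and the final computation. That computation is an exhaustive search, and I have not optimized its running time.

**Approach.** The starting point is the image connectedness tester of Berman, Murzabulatov, Raskhodnikova and Ristache [BMRR]. They observe that the squares of a quadtree can be decoupled at a price proportional to their side length. They then telescope a global connectivity cost into terms bounded by side lengths, and sample each square at a rate proportional to its side.

We turn this accounting into a 1 + ε approximation. For Steiner tree, each term can be read from a coarse picture of one cell (Section 3).

For TSP, degree parity couples distant scales. We show that the cells where a tour has a choice to make have total size $O_\varepsilon(\mathrm{OPT})$, with no factor log Δ (Section 4). Decoupling a small fraction of them leaves only $O_\varepsilon(1)$ nested minimizations (Section 5). We evaluate these by nested sampling, again at a rate proportional to side length (Section 6).

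Other borrowed ideas are:

- random dissection and patching [A];
- light spanners [RS] and sparsity-sensitive patching [KNW];
- the cell property of [BKM];
- Baker's shifting technique [B].

Lemma 5 is in the spirit of Jones's travelling salesman theorem [J]. Recursive sampling on trees appears in, for example, [AKO].

## 2. The dissection

Assume that Δ is a power of two, ε is small, and $|P|\ge2$. It suffices to achieve error $O(\varepsilon)$. Write $|G|$ for the Euclidean length of a multigraph $G$.

### 2.1 Cells

Let $L=d(\log_2\Delta+1)$. The *boxes* of level 0 are the points of $\mathbb Z^d$. To pass from level $j$ to level $j+1$, pair up consecutive slabs of boxes in direction $j \bmod d$. There are two pairings, and a fair coin chooses one. In the last $d$ steps, choose instead a pairing that puts all of $[\Delta]$ in one slab.

A box $Q$ of level $j$ has *size* $s_Q=s_j=2^{\lfloor j/d\rfloor}$ and diameter at most $2\sqrt d\,s_Q$. A *cell* is a box that meets $P$. A cell is *split* if it has two child cells. The *root* is the smallest cell containing $P$. Unless stated otherwise, we consider only the root and its descendants. Put
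$$S=\sum_Qs_Q .$$

For a pair $f$ of cells of the same level, let $s_f$ be their size and $\ell(f)$ the $\ell_1$ distance between their centres. The *image* of $f$ at a higher level is the pair of ancestors. For an edge $e$, let $\ell_j(e)$ be the value of $\ell$ on its image at level $j$.

A random pairing halves the difference of two slab indices in expectation, and it doubles the slab width. The last $d$ pairings make the difference zero. Therefore:

> **(M)** Along the images of any pair, $\ell$ is a nonnegative supermartingale. It is at least $s_j$ if the cells are still distinct at level $j$.

For the rest of this section, $G$ is any connected multigraph on $P$ that does not depend on the dissection. If there are $N_j$ cells of level $j$, then $s_j(N_j-1)\le\sum_{e\in G}\ell_j(e)$. Below the root $N_j\ge2$, so
$$\mathbb E S=O(L|G|).\tag{1}$$

**Lemma 3.** Fix levels $0=j_0<j_1<\cdots$. For a cell $Q$ of level $j_i$ with $i\ge1$, let $\kappa(Q)$ be the number of components of $G[P\cap Q]$ after each cell of level $j_{i-1}$ is contracted. Then
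$$\mathbb E\sum_Qs_Q(\kappa(Q)-1)=O(|G|).$$

*Proof.* Let $T_0$ be a spanning tree of $G$. On reaching level $j_i$, choose $T_i\subseteq T_{i-1}$ to be a spanning tree on the cells of that level. Below, $Q$ ranges over these cells.

At most $N_{j_{i-1}}-\sum_Q\kappa(Q)$ edges of $T_{i-1}$ lie inside such cells. So at least $\sum_Q\kappa(Q)-1$ join distinct cells, and only $N_{j_i}-1$ are kept. Hence
$$\ell_{j_i}(T_i)+\sum_Qs_Q(\kappa(Q)-1)\le\ell_{j_i}(T_{i-1}).$$
Take expectations, apply (M), and sum over $i$. ∎

### 2.2 Links

A *contact* is a pair of cells of level $j$ that share a facet perpendicular to direction $j\bmod d$. A *link* is a pair of distinct cells of one level that is a contact or is joined by an edge of $G$.

The *children* of a link $\{U,V\}$ are the links $\{U',V'\}$ that are $d$ levels lower and have $U'\subseteq U$, $V'\subseteq V$. There are at most $4^d$ of them. The image of a contact $d$ levels higher is again a contact, unless its cells have merged.

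The two children of a split cell $Q$ form a contact. This link and its descendants form a tree $\mathcal T_Q$. Each link lies in at most one such tree.

A link is *special* if at least one of the following holds:

- its level is below $d$;
- it has at least two children;
- it is a contact and none of its children is a contact.

Every other link has exactly one child.

**Lemma 4.** We have $\mathbb E\sum_{f\text{ special}}\ell(f)=O(|G|)$. Moreover, for $0<\delta\le1/8$,
$$\mathbb E\sum_{Q\text{ split}}\ \sum_{f\in\mathcal T_Q\text{ special}}\min(s_f,\delta s_Q)=O(\delta\log(1/\delta))\,|G|.\tag{2}$$

*Proof.* Call a contact *bare* if no edge of $G$ joins its cells. With probability at least 1/2, the next step merges a bare contact into a cell with $\kappa=2$. Lemma 3, applied to all levels, shows that bare contacts contribute $O(|G|)$.

By (M), the other links of level below $d$ also contribute $O(|G|)$.

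Next consider a contact that is the image of an edge $e$ and has no contact child. Its level is the first in its residue class modulo $d$ at which the image of $e$ is a contact. By optional stopping, such links contribute $O(|e|)$ for each $e$.

It remains to count links with several children. Let $\mathrm{ch}(f)$ be the number of children of $f$, and let $Z_j$ be the sum of $\ell$ over links of level $j$. For $j\ge d$, (M) gives
$$\mathbb E\sum_{f\text{ of level }j}(\mathrm{ch}(f)-1)\ell(f)\le\mathbb EZ_{j-d}-\mathbb EZ_j .$$
Sum over $j$. The right side totals at most $\sum_{j<d}\mathbb EZ_j=O(|G|)$. The only negative terms on the left come from bare contacts. This proves the first claim.

For (2), condition on the dissection up to the level of $f$. This determines whether $f$ is special. Let $J$ be the last level at which its image consists of distinct cells. If $f\in\mathcal T_Q$, then $s_Q\le2s_J$. By (M), $\Pr[s_J\ge y]\le\ell(f)/y$. Thus
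$$\mathbb E\min(s_f,2\delta s_J)\le\delta s_f+\int_{\delta s_f}^{s_f}\frac{2\delta\ell(f)}y\,dy=O(\delta\log(1/\delta))\,\ell(f).$$
Now apply the first claim. ∎

### 2.3 Pictures and bridges

Let $m$ be a multiple of $d$, chosen later, with $\eta:=2^{-m/d}\le1/L$.

The *pixels* of a cell $Q$ of level $j$ are its descendant cells of level $\max(0,j-m)$. They have diameter $O(\eta s_Q)$. The *picture* of $Q$ lists the number of points in each of its sub-boxes of level $\max(0,j-m-1)$.

The *representative* of a cell is the point reached by always descending to the first nonempty child. The *ports* of $Q$ are the representatives of its pixels. A port of an ancestor of $Q$ that lies in $Q$ is also a port of $Q$. The algorithm names ports by their pixels.

For a split cell $Q$ of level $j$, start at the top of $\mathcal T_Q$. Move to the first child that is a contact, for as long as one exists at level at least $j-m$. Let $f_Q$ be the final contact. The *bridge* $b_Q$ joins the representatives of its two cells. It joins two ports, is identified by the picture, and does not depend on $G$.

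Either $f_Q$ is special or $s_{f_Q}=O(\eta s_Q)$. So Lemma 4 and (1) give
$$\mathbb E\sum_{Q\text{ split}}|b_Q|=O(|G|).\tag{3}$$

We also need the following fact.

> **(B)** Among the bridges of proper ancestors of a cell $R$ that have an endpoint in $R$, all but $O(1)$ have length at least $s_R$.

Indeed, each bridge crosses the hyperplane that divides its cell. These hyperplanes are distinct slab boundaries at the level of $R$. Only $O(1)$ of them pass within distance $s_R$ of $R$.

### 2.4 Streaming tools

We use two standard linear sketches for integer vectors whose dimension and entries are at most $N$.

- The support size can be estimated within 1 ± 1/4, with failure probability $1/N$, in polylog $N$ bits [KaNW].
- A vector with at most $n$ nonzero entries can be recovered exactly in $\mathrm{poly}(n,\log N)$ bits, by Reed–Solomon syndrome decoding.

Applying the first sketch to every level finds the level $j^*$ of the root and a power of two $S'\in[S,4S]$. It also detects the case $|P|\le1$. We run the rest of the algorithm for all $O(L^2)$ guesses of $(j^*,S')$, with fresh randomness, and use the right copy at the end. So we may assume that $j^*$ and $S'$ are known in advance.

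## 3. Steiner tree: proof of Theorem 2

Let $r=\lceil1/\varepsilon\rceil$, $q=d\lceil\log_2(1/\varepsilon)\rceil$ and $h=\lceil(r+q)/\varepsilon\rceil=O(\varepsilon^{-2})$. Choose θ uniformly from $\{1,\dots,h\}$. The *block levels* are $0,\theta,\theta+h,\dots$, up to the first one that is at least $L$. Here we allow cells above the root, and continue the dissection arbitrarily past level $L$.

A *block* is a cell at a positive block level. Its *parts* are its descendant cells at the preceding block level. Let $g(Q)$ be the least length of a network that connects all parts of $Q$, when the points within each part count as already connected. The union of these networks connects $P$, so
$$\sum_Qg(Q)\ge\mathrm{St}(P).$$
We show that the expectation of this sum is $(1+O(\varepsilon))\mathrm{St}(P)$.

By the theorem of Borchers and Du [BD], there is a connected hypergraph on $P$ whose hyperedges $K$ have at most $2^r$ points and satisfy $\sum_K\mathrm{St}(K)\le(1+1/r)\mathrm{St}(P)$. Let $G$ be the union of their minimum spanning trees. Then $|G|=O(\mathrm{St}(P))$.

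Assign each $K$, and each edge of $G$, to the lowest block containing it. Call $e\in\mathrm{MST}(K)$ *stray* if $e$ and $K$ are assigned to different blocks.

Let $j(e)$ and $j(K)$ be the levels of the smallest cells containing $e$ and $K$. Always $j(e)\ge d\log_2|e|-O(1)$. By (M), $\Pr[j(K)>j]=O(\mathrm{St}(K)/s_j)$, so $\mathbb Ej(K)\le d\log_2\mathrm{St}(K)+O(1)$. Therefore
$$\Pr[e\text{ is stray}]\le\frac{\mathbb E[j(K)-j(e)]}h=O\!\left(\frac{1+\log(\mathrm{St}(K)/|e|)}h\right).$$
By concavity of the logarithm, the stray edges of $K$ have expected length $O(r/h)\mathrm{St}(K)=O(\varepsilon)\mathrm{St}(K)$.

For a block $Q$ of level $j$, build a network in three steps.

1. Take the Steiner trees of the hyperedges assigned to $Q$, and the stray edges assigned to $Q$. With the parts contracted, at most $\kappa(Q)$ components remain. Here κ is as in Lemma 3, for the block levels.
2. Add at most $\kappa(Q)-1$ segments, each of length $O(\varepsilon s_Q)$, so that each descendant of level $\max(0,j-q)$ has all its points in one component.
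3. Add the bridges of the split cells in $Q$ of level greater than $j-q$. Everything is now connected.

Over all blocks, step 2 has expected cost $O(\varepsilon|G|)$ by Lemma 3. Each bridge is used at most once, and with probability at most $q/h\le\varepsilon$. By (3), step 3 also has expected cost $O(\varepsilon|G|)$. This proves the claim about the expectation.

Choose the least $m$ with $\eta\le\varepsilon/(2^hL)$. An optimal network for $g(Q)$ has $O(2^h)$ attachment points and Steiner points. Exhaustive search on the picture therefore computes $g(Q)$ within $O(2^h\eta s_Q)=O(\varepsilon s_Q/L)$. Also $g(Q)=O(2^hs_Q)$. At most one block above the root has $g>0$. We attribute its term to the root, where the same bounds hold.

Select each box $Q$ of level at most $j^*$ with probability $s_Q/S'$, pairwise independently. Sum the computed terms of the selected cells, with weights $S'/s_Q$. This is an unbiased estimate of the sum of all computed terms, and its variance is $O(4^hS^2)$. Averaging $M=O(4^hL^2/\varepsilon^2)$ trials gives expected error $O(\varepsilon S/L)$. By (1), this averages to $O(\varepsilon)\mathrm{St}(P)$.

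The expected number of selected cells is at most $M$, so sparse recovery retrieves their pictures with probability 0.99. Markov's inequality, applied to the estimation error and to $\sum g(Q)-\mathrm{St}(P)\ge0$, completes the proof for trees.

For forests we use the reduction in [CJKV]. Keep one sketch per colour, with shared seeds, and repeat $O(c)$ times. By linearity and taking medians, we estimate the Steiner tree cost of all $2^c$ unions of colours. Then minimize over partitions of the colours. ∎

## 4. A graph in which tours have few choices

From now on, $G$ is an optimal tour and $\mathrm{OPT}=|G|$. Set
$$\delta=\frac{\varepsilon}{\log_2(1/\varepsilon)},\qquad\nu=\delta^{-d},\qquad\gamma=\frac1{\nu L},\qquad c_0=2\sqrt d+2 .$$
Choose the least $m$ with $\eta\le\varepsilon/(4c_0\nu^2L^2)$. Then $2^m=\mathrm{poly}(L/\varepsilon)$.

### 4.1 Excess

Let $D_Q$ be the diameter of $P\cap Q$. For a split cell, compute from its picture a number
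$$\omega(Q)\in[D_Q+\gamma s_Q,\ D_Q+2\gamma s_Q].$$
A cell with one child inherits ω from that child, and $\omega=0$ at level 0. Thus $D_Q\le\omega(Q)\le c_0s_Q$ for all cells.

For split $Q$, let $t(Q)$ be the largest level $t$ with $c_0s_t\le\delta\omega(Q)$, or 0 if there is none. The *pieces* of $Q$ are its descendant cells of level $t(Q)$. There are $O(\nu)$ pieces, and each piece $R$ has $\omega(R)\le\delta\omega(Q)$. Since $\eta\le\delta\gamma/(4c_0)$, pieces are no smaller than pixels.

The bridges of the split cells in $Q$ above level $t(Q)$ form a tree on the pieces. Call it the *skeleton* of $Q$. Give each piece $R$ weight $\omega(R)$, and give each bridge its length. Let $\Lambda(Q)$ be the total weight.

For $u,v\in P\cap Q$, let $w(u,v)$ be the weight of the skeleton path between their pieces, including both end pieces. Then $w(u,v)\ge|uv|$. So the *excess*
$$x(Q)=\Lambda(Q)-D_Q$$
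is nonnegative.

**Lemma 5.** $\mathbb E\sum_{Q\text{ split}}x(Q)=O(\log(1/\delta))\,\mathrm{OPT}$.

*Proof.* For a split cell $Q$ with children $Q_0,Q_1$, put
$$\lambda(Q)=\omega(Q_0)+\omega(Q_1)+|b_Q|+2\gamma s_Q-\omega(Q)\ \ge0 .$$
The ω terms telescope, so $\sum\lambda(Q)\le\sum|b_Q|+2\gamma S$. This has expectation $O(\mathrm{OPT})$ by (1) and (3).

Telescoping within one skeleton shows that $x(Q)$ is at most the sum of $\lambda(Q')$ over split cells $Q'\subseteq Q$ above level $t(Q)$. It remains to show that each $Q'$ is counted $O(\log(1/\delta))$ times.

If $Q$ counts $Q'$, then $D_Q<\rho:=c_0s_{Q'}/\delta$. So the hyperplane dividing $Q$ passes within distance ρ of the representative of $Q'$. There are $O(\log(1/\delta))$ ancestors of size at most $4\rho$. The hyperplanes of larger ancestors are distinct, and parallel ones are more than $2\rho$ apart. So at most $d$ larger ancestors count $Q'$. ∎

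### 4.2 The graph H

From the picture of a split cell, compute $\tilde x(Q)$ with
$$x(Q)\le\tilde x(Q)\le x(Q)+O(\nu\gamma s_Q).$$
Make $Q$ *active*, independently of other cells, with probability
$$p(Q)=\min\Big(1,\frac{\tilde x(Q)}{\delta\,\omega(Q)}\Big).$$
By Lemma 5 and (1),
$$\mathbb E\sum_{Q\text{ active}}\omega(Q)=O(\delta^{-1}\log(1/\delta))\,\mathrm{OPT}.\tag{4}$$

Each split cell *owns* its bridge. An active cell also owns a clique on the representatives of its pieces. These edges form the multigraph $H$. For any multigraph $X$ whose edges have owners, $X_Q$ denotes the edges owned by $Q$ and its descendants, on the vertex set $P\cap Q$.

**Lemma 6.** Fix the dissection, a cell $Q$, and $u,v\in P\cap Q$. Over the activation coins, the expected distance from $u$ to $v$ in $H_Q$ is at most each of

1. $(1+8\delta)\,\omega(Q)$;
2. $|uv|+20\delta\,\omega(Q)$.

*Proof.* We use induction on the level. Only split cells need an argument. Write $\alpha=1+8\delta\le2$, and abbreviate $\omega,x,p,D$.

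If $Q$ is active, travel from $u$ to the representative of its piece, along a clique edge, and on to $v$. By induction, the expected length is at most
$$\min(D,\,|uv|+2\delta\omega)+4\delta\omega .$$
If $Q$ is inactive, follow the skeleton. By induction, the expected length is at most $\alpha w(u,v)\le\alpha(\omega+x)$.

So the expected distance is at most
$$p(1+4\delta)\omega+(1-p)\alpha(\omega+x)=\alpha\omega-4\delta p\omega+(1-p)\alpha x.$$
Either $p=1$ or $p\delta\omega\ge x$. In both cases this is at most $\alpha\omega$, which proves (1).

For (2), the active case is already covered. So suppose that $Q$ is inactive. Then $p<1$ and $x\le\delta\omega$.

Take $y,z\in P\cap Q$ with $|yz|=D$. Their skeleton path has weight between $D$ and $D+x$, and the rest of the skeleton has weight at most $x$. Name $y,z$ so that, going from $y$ to $z$, the branch to $u$ leaves this path no later than the branch to $v$.

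The three paths $y$–$u$, $u$–$v$ and $v$–$z$ together cover the $y$–$z$ path once, apart from at most two repeated pieces. Each has weight at most $x$ outside it. Hence
$$w(y,u)+w(u,v)+w(v,z)\le D+4x+2\delta\omega\le D+6\delta\omega .$$
Also $w(y,u)+w(v,z)\ge|yu|+|vz|\ge D-|uv|$. So $w(u,v)\le|uv|+6\delta\omega$. Multiplying by α and using $|uv|\le\omega$ gives (2). ∎

### 4.3 A good tour in H

**Lemma 7.** There is a multiset $X$ of edges of $H$ with $\mathbb E|X|\le(1+O(\varepsilon))\mathrm{OPT}$ such that:

- (a) $X$ connects $P$ and all its degrees are even;
- (b) for every cell $Q$, the points in each pixel of $Q$ lie in one component of $X_Q$.

*Proof.* We modify $G$. An edge not yet routed in $H$ is owned by the smallest cell containing its endpoints. We use three operations:

- add a doubled edge;
- delete two of at least three copies of an edge with the same owner;
- replace an edge by a walk with the same ends, whose edges are owned by its owner or by descendants of its owner.

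These preserve degree parities. They never separate two points that are connected in some $X_Q$. The tour edges are called *main*, and we will also create *auxiliary* edges.

*Step 1: pixels.* For each $Q$, add doubled auxiliary edges inside its pixels to obtain (b). We need fewer pairs than $G[P\cap Q]$ has components, hence at most the number of tour edges leaving $Q$. Charge $O(\eta s_Q)$ for each pair. By (M), the expected total charge is $O(\eta L)\mathrm{OPT}$.

*Step 2: merging nearby edges.* Fix a split cell $Q$. A link $\{U,V\}\in\mathcal T_Q$ *carries* the main edges between $U$ and $V$. Call a link $f$ *small* if $s_f\le\delta s_Q$, and *large* otherwise.

Visit the small links from the bottom up. At each special link $f=\{U,V\}$, replace every carried edge $uv$ by the walk $u,\mathrm{rep}(U),\mathrm{rep}(V),v$. The middle edge is main and the other two are auxiliary. Then reduce the middle edge to at most two copies.

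By induction, each small link carries at most two main edges after its visit. So a special link carries $O(1)$ edges before its visit. This also holds at levels below $d$, where cells have $O(1)$ points. Charge $O(s_f)$ to $f$.

*Step 3: the remaining main edges.* Let $n_Q$ be the number of large special links in $\mathcal T_Q$.

Suppose $n_Q\ge1$. The large links and the maximal small links form a tree with at most $1+4^dn_Q$ leaves. Every main edge owned by $Q$ is carried by a leaf, and each leaf carries $O(1)$ edges. Route these $O(n_Q)$ edges in $H_Q$. By Lemma 6(2), the expected increase in length is $O(n_Q\delta s_Q)$. Charge $O(\delta s_Q)$ to each large special link.

Suppose $n_Q=0$. Then $\mathcal T_Q$ descends without branching to its highest special link $f'$, which is small. So $Q$ owns at most two main edges. One of $f'$ and $f_Q$ is an ancestor of the other, or they are equal. Let $f$ be the higher one.

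The main edges and the bridge $b_Q$ all join the two cells of $f$. Reroute the main edges through $b_Q$, using auxiliary edges inside these cells, and charge $O(s_f)$. Either $f=f'$ is small and special, or $f=f_Q$ is not special and $s_f=O(\eta s_Q)$.

*Step 4: auxiliary edges.* Route each auxiliary edge by Lemma 6(1), applied to its owner. An edge inside a cell $U$ has expected cost $O(s_U)$, which the charges above cover.

The pairs routed in steps 3 and 4 depend only on the dissection, so Lemma 6 does apply to them. By (1) and (2), the expected total charge is
$$O(\delta\log(1/\delta)+\eta L)\,\mathrm{OPT}=O(\varepsilon)\,\mathrm{OPT}.\qquad∎$$

### 4.4 The price of decoupling a cell

A *terminal* of $Q$ is a point of $P\cap Q$ that is an endpoint of the bridge, or a piece representative, of some split proper ancestor of $Q$. Terminals are ports. Only terminals can meet edges of $H$ owned by proper ancestors.

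Let $\tau(Q)$ be the MST length of the terminals. Every cell has $O(\nu L)$ terminals, so
$$\tau(Q)=O(\nu Ls_Q).\tag{5}$$

**Lemma 8.** $\mathbb E\sum_{Q\text{ active}}\tau(Q)=O(\varepsilon^{-1}\log^2(1/\varepsilon))\,\mathrm{OPT}$.

*Proof.* Let $\beta(Q)$ count the bridges of proper ancestors that end in $Q$ and have length at least $s_Q$. Summing a geometric series for each bridge gives
$$\sum_Q\beta(Q)s_Q=O\Big(\sum_Q|b_Q|\Big).$$

We claim that $\tau(Q)=O(\Lambda(Q)+\beta(Q)s_Q)$ for split $Q$. Take the skeleton bridges. Join each of their endpoints, and each terminal, to the representative of its piece. The result is connected. A join inside a piece $R$ costs at most $\omega(R)\le c_0s_R$. There are three kinds of joins.

- *Endpoints of skeleton bridges.* By (B), all but $O(1)$ per piece are paid for by the length of the bridge itself. The total is $O(\Lambda(Q))$.
- *Piece representatives of split ancestors $Q^+$.* We have $\omega(Q^+)\ge\omega(Q)/2$, so $t(Q^+)\ge t(Q)-d$. Hence each piece of $Q$ contains at most $2^d$ such points in all. The total is $O(\Lambda(Q))$.
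- *Endpoints of bridges of ancestors.* By (B), there are $\beta(Q)+O(1)$ of them. The total is $O(\beta(Q)s_Q+\Lambda(Q))$.

Doubling and shortcutting this network proves the claim. Since $\Lambda(Q)\le\omega(Q)+x(Q)$, the lemma follows from (3), (4) and Lemma 5. ∎

## 5. A dynamic program with few nested minimizations

### 5.1 Three types of cells

Let $W(Q)=\sum_{R\subseteq Q}s_R$, summed over cells. Let $A$ be the least power of two that is at least $\nu L^3/\varepsilon$.

We test the size of $W(Q)$ as follows. Mark each box $R\subseteq Q$ with probability $s_R/(As_Q)$, by thresholding a pairwise independent hash of $R$. Keep one counter, the sum of the point counts of the marked boxes. By the inequalities of Markov and Chebyshev:

- if $W(Q)\le As_Q/8$, the counter is positive with probability at most 1/8;
- if $W(Q)\ge8As_Q$, it is positive with probability at least 7/8.

Repeat this with $O(L)$ hash functions, shared by all cells. Call $Q$ *heavy* if most of its counters are positive. With probability at least 0.99, for all cells,
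$$Q\text{ heavy}\Rightarrow W(Q)\ge As_Q/8,\qquad Q\text{ not heavy}\Rightarrow W(Q)\le8As_Q.\tag{6}$$

The *anchors* are the root and the heavy cells. The *zone* of an anchor $Z$ consists of $Z$ and the non-anchor cells whose nearest anchor ancestor is $Z$. The *rank* of a non-anchor cell $Q$ in this zone is the number of active cells on the path from $Q$ to $Z$, including $Q$ and excluding $Z$.

Let $k=\lceil\varepsilon^{-2}\log_2^2(1/\varepsilon)\rceil$, and choose a uniform residue θ modulo $k$.

- A cell is *cut* if it is an anchor, or if it is active and its rank is θ modulo $k$.
- Any other active cell is *free*.
- All remaining cells are *passive*.

A downward path with no cut cell contains fewer than $k$ free cells.

Under (6), the heavy cells have total size at most $8\sum_QW(Q)/A\le8(L+1)S/A$. The root has no terminals. Every active non-anchor cell is cut with probability $1/k$. So (1), (5) and Lemma 8 give
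$$\mathbb E\Big[\mathbf 1_{(6)}\sum_{Q\text{ cut}}\tau(Q)\Big]=O(\varepsilon)\,\mathrm{OPT}.\tag{7}$$

### 5.2 States and moves

A *state* of $Q$ is a pair $\sigma=(T,\Pi)$, where $T$ is an even set of ports and Π is a partition of the pixels. A multigraph on $P\cap Q$ *realizes* σ if its odd-degree vertices are exactly $T$ and the points of each class of Π lie in one component. Let $\sigma^*$ be the state with $T=\emptyset$ and a single class. The logarithm of the number of states is $\mathrm{poly}(L/\varepsilon)$.

A *move* for σ consists of a multigraph $y$ on the ports, with multiplicities at most two, and a state $\sigma_i=(T_i,\Pi_i)$ for each child cell $Q_i$. It must satisfy two conditions.

- $T$ is the symmetric difference of the sets $T_i$ and the set of odd-degree vertices of $y$.
- If the points of each class of each $\Pi_i$ are regarded as connected, then adding $y$ connects the points of each class of Π.

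Both conditions can be checked from the picture. Realizations of the $\sigma_i$, together with $y$, realize σ.

From the picture, assign each pair of ports $u,v$ a *cost* in $[\,|uv|,\,|uv|+O(\eta s_Q)\,]$ that is a multiple of η. The cost of a move is the cost of $y$. Let $\mu_Q(T)$ be the least cost of a perfect matching of $T$.

Every state has a *default move*. If $Q$ has one child, it passes the same requirements to that child. If $Q$ is split, with bridge $a_0a_1$ and $a_i\in Q_i$, the default move is as follows.

- Use the bridge once if $|T\cap Q_0|$ is odd. Otherwise, use it twice if some class meets both children, and not at all if none does.
- Let $T_i=T\cap Q_i$, with $a_i$ toggled if the bridge is used once.
- Let $\Pi_i$ be the restriction of Π to $Q_i$, with all classes that meet both children merged into the class of $a_i$.

Define $F_Q=0$ at level 0. The *value* of a move is its cost plus $\sum_iF_{Q_i}(\sigma_i)$. Set
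$$F_Q(\sigma)=\begin{cases}
\text{the value of the default move for }\sigma,&Q\text{ passive},\\
\text{the least value of a move for }\sigma,&Q\text{ free},\\
\mu_Q(T)+\text{the least value of a move for }\sigma^*,&Q\text{ cut}.
\end{cases}$$
Let $F^*=F_{\rm root}(\sigma^*)$.

**Lemma 9.** Under (6), $F^*\ge\mathrm{OPT}$. Moreover, $\mathbb E[\mathbf 1_{(6)}(F^*-\mathrm{OPT})]=O(\varepsilon)\,\mathrm{OPT}$.

*Proof.* By induction, some multigraph of length at most $F_Q(\sigma)$ realizes σ. At the root this multigraph is connected and Eulerian, so it can be shortcut to a tour.

For the upper bound, take $X$ from Lemma 7, with multiplicities reduced to at most two. We show by induction that whenever $X_Q$ realizes σ,
$$F_Q(\sigma)\le|X_Q|+3\sum_{R\subseteq Q\text{ cut}}\tau(R)+O(\nu^2L\eta)\sum_{R\subseteq Q}s_R .$$
The last term pays for rounding the costs of $O(\nu^2+\nu L)$ edges per cell.

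*Passive cell.* The case of one child is immediate. Otherwise, the only edges of $X_Q$ between the children are copies of the bridge. Parity and connectivity force at least as many copies as the default move uses, with the same parity. They also force each $X_{Q_i}$ to realize the default state.

*Free cell.* Let $y$ consist of the edges of $X$ owned by $Q$. Let $\sigma_i$ record the odd vertices and the components of $X_{Q_i}$. The odd vertices are ports, and the components partition the pixels by Lemma 7(b). So this is a move for σ.

*Cut cell.* At the root, argue as for a free cell, since $X$ realizes $\sigma^*$. Elsewhere, Lemma 7(a) implies that $T$ consists of terminals and that every component of $X_Q$ contains a terminal.

In the MST of the terminals, take the edges of the $T$-join once and all other edges twice. Adding this multigraph to the edges owned by $Q$ gives a move for $\sigma^*$, with child states as in the free case. The added length is at most $2\tau(Q)$. The $T$-join also shows that $\mu_Q(T)\le\tau(Q)$, up to rounding.

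This completes the induction. At the root, apply Lemma 7, (7) and (1). ∎

## 6. Evaluating the program in one pass

Until Section 6.3, fix the dissection, $S'$ and the cell types, and assume (6).

### 6.1 Telescoping and percolation

Define $f_Q(\sigma)$ by the same recursion as $F_Q(\sigma)$, except that $f_Q(T,\Pi)=\mu_Q(T)$ at cut cells. For a cut cell, put
$$g_Q=\min_{\text{moves for }\sigma^*}\Big[\text{cost}+\sum_if_{Q_i}(\sigma_i)\Big].$$
Terms that do not depend on the state pass through every minimum. Hence
$$F^*=\sum_{Q\text{ cut}}g_Q .$$

Any move or matching at $Q$ costs at most $Us_Q$, where $U=O(4^m)$. A cell that is not cut is not heavy, so it has $f_Q\le UW(Q)\le8AUs_Q$. With $B=17AU$, it follows that
$$0\le f_Q(\sigma)\le Bs_Q,\qquad0\le g_Q\le Bs_Q .\tag{8}$$
So, as in [BMRR], we have a sum of terms bounded in terms of side lengths.

A *percolation* declares each box $R$ open with probability $s_R/s_{\mathrm{parent}(R)}\in\{\frac12,1\}$, using $2L$-wise independent bits. A box $R\subseteq Q$ is *reached from* $Q$ if all boxes on the path from $R$ to $Q$, excluding $Q$, are open. This has probability $s_R/s_Q$. If $R$ is reached, so is every box on that path.

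**Lemma 10.** Let $\mathcal A$ be a set of cells contained in $Q$. Suppose that no heavy proper descendant of $Q$ has a proper descendant in $\mathcal A$. If $N$ cells of $\mathcal A$ are reached from $Q$, then
$$\mathbb EN^2\le(17A)^2(L+1).$$

*Proof.* For a cell $C\subseteq Q$, let $a(C)=\sum_{R\in\mathcal A,\,R\subseteq C}s_R$. If $C\ne Q$, then $a(C)\le s_C$ when $C$ is heavy, and $a(C)\le8As_C$ otherwise. So $a(C)\le17As_C$ for all $C$, including $Q$.

Two cells $R,R'$ with lowest common ancestor $C$ are both reached with probability $s_Rs_{R'}/(s_Qs_C)$. Therefore
$$\mathbb EN^2\le\sum_C\frac{a(C)^2}{s_Qs_C}\le\frac{17A}{s_Q}\sum_Ca(C)\le\frac{17A(L+1)\,a(Q)}{s_Q}.\qquad∎$$

We also use a standard consequence of symmetrization and the sub-Gaussian maximal inequality. For independent copies $Y_1,\dots,Y_M$ of a random vector $Y\in\mathbb R^n$,
$$\mathbb E\Big\|\frac1M\sum_tY_t-\mathbb EY\Big\|_\infty\le2\sqrt{\frac{2\ln(2n)\,\mathbb E\|Y\|_\infty^2}M}.\tag{9}$$

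### 6.2 The estimator

Let $\xi=\varepsilon/L$, and let $M=\mathrm{poly}(L/\varepsilon)$ be a sufficiently large power of two. Prepare *generations* $1,\dots,k+1$, each consisting of $M$ percolations. All seeds are independent.

**Estimating one term.** Let $\Phi(Q)$ be the set of cells $R\subseteq Q$ such that every cell on the path from $Q$ to $R$, except possibly $R$, is passive. A state σ of $Q$ determines a state $\sigma_R$ of each $R\in\Phi(Q)$ through the default moves along this path. Thus
$$f_Q(\sigma)=\sum_{R\in\Phi(Q)}z_R(\sigma_R).$$
Here $z_R$ is the cost of the default move if $R$ is passive (zero at level 0), and $z_R=f_R$ otherwise.

Define $\hat f^{\,i}_Q(\sigma)$ to be the average, over the percolations of generation $i$, of
$$\sum_{R\in\Phi(Q)\text{ reached from }Q}\frac{s_Q}{s_R}\,\hat z_R(\sigma_R).\tag{10}$$
If $R$ is passive or cut, then $\hat z_R=z_R$, computed from the picture of $R$. If $R$ is free, compute $\hat z_R$ by minimizing over moves, using $\hat f^{\,i+1}$ for the children of $R$.

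For a cut cell $Q$, define $\hat g_Q$ by using $\hat f^{\,2}$ for its children. The recursion stops at cut cells and passes through fewer than $k$ free cells on any path. So the generations suffice.

Let $e^i(Q)=\mathbb E\max_\sigma|\hat f^{\,i}_Q(\sigma)-f_Q(\sigma)|$. First replace $\hat z$ by $z$ in (10). The resulting vector, indexed by σ, has mean $f_Q$. Its entries are at most $Bs_QN$, where $N$ counts the reached cells of $\Phi(Q)$. Heavy cells are cut, so Lemma 10 applies. By (9), the average over $M$ percolations has expected maximum error at most $\xi s_Q$.

Now restore $\hat z$. A minimum changes by at most the largest change in its arguments. Later generations are independent of generation $i$, and the weight $s_Q/s_R$ cancels the probability of reaching $R$. Hence
$$e^i(Q)\le\xi s_Q+\sum_{R\in\Phi(Q)\text{ free}}\ \sum_{R'\text{ child of }R}e^{i+1}(R').$$
Unroll this from the children of all cut cells. Each cell occurs at most once, so
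$$\sum_{Q\text{ cut}}\mathbb E|\hat g_Q-g_Q|\le\xi S.\tag{11}$$

**Summing the terms.** Run $M$ independent trials. In trial $t$, *select* each box $Z$ of level at most $j^*$ with probability $s_Z/S'$, pairwise independently. For each selected anchor $Z$, take every cut cell $Q$ in its zone that is reached from $Z$ in percolation $t$ of generation 1, and add $(S'/s_Q)\,\hat g_Q$. The output $\hat F$ is the average over the trials.

Each cut cell is counted in a trial with probability exactly $s_Q/S'$. So with $g$ in place of $\hat g$, a trial has mean $F^*$. Different zones use different percolation bits, so their contributions are uncorrelated. By (8) and Lemma 10, the variance of such a trial is at most
$$\sum_Z\frac{S'}{s_Z}(Bs_Z)^2(17A)^2(L+1)\le4(17AB)^2(L+1)S^2 .$$
For large enough $M$, the average therefore has expected error at most $\xi S$. The values $\hat g_Q$ are independent of the selections and of generation 1. Adding (11) gives
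$$\mathbb E|\hat F-F^*|\le2\xi S.\tag{12}$$

### 6.3 The sketch

The *record* of a box consists of its picture and its $O(L)$ heaviness counters. It has $\mathrm{poly}(L/\varepsilon)$ entries, is linear in the input, and is zero for an empty box.

Let $\mathcal S_0$ be the set of boxes selected in some trial. Let $\mathcal S_i$ be the set of boxes reached, in some percolation of generation $i$, from a box of $\mathcal S_{i-1}$ or from a child of such a box. These sets are nested. They depend on the seeds but not on the points in the stream. Membership of a box can be decided from the bits along its ancestor path. Every cell that the estimator inspects lies in $\mathcal S_{k+1}$.

Suppose that $\Pr[R\in\mathcal S_{i-1}]\le Cs_R/S'$ for all $R$. A union bound over ancestors and percolations gives
$$\Pr[R\in\mathcal S_i]\le\sum_{Q\supseteq R}\frac{Cs_Q}{S'}\cdot M\cdot\frac{3s_R}{s_Q}\le3(L+1)M\,\frac{Cs_R}{S'} .$$
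We may start with $C=M$. Since $S\le S'$, the expected number of nonempty boxes in $\mathcal S_{k+1}$ is at most
$$n^*=M\big(3(L+1)M\big)^{k+1}=(L/\varepsilon)^{O(k)} .$$

During the stream, maintain a sparse recovery sketch of the vector of all records of boxes in $\mathcal S_{k+1}$, with capacity for $100n^*$ records. An update affects at most $L+1$ boxes. Recovery succeeds with probability at least 0.99.

After the stream, draw θ, and draw and store the activation coins of the recovered cells. Their activation probabilities depend only on their pictures. The type of each inspected cell is determined by the path from its anchor, and this whole path has been recovered.

Evaluate $\hat F$ recursively, enumerating moves one at a time. States, moves, seeds and numerical values each take $\mathrm{poly}(L/\varepsilon)$ bits. So the total space is $(L/\varepsilon)^{O(k)}$.

The estimates of Section 2.4, the event (6) and sparse recovery all succeed with probability at least 0.97. By (1) and (12), the estimation error has expectation $O(\varepsilon)\mathrm{OPT}$ on the first two events. Apply Markov's inequality to this error and to the nonnegative quantity in Lemma 9. With probability at least 2/3,
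$$|\hat F-\mathrm{OPT}|=O(\varepsilon)\,\mathrm{OPT}.$$
Rescaling ε proves Theorem 1. ∎

It remains open whether the exponent of log Δ for TSP can be made independent of ε, as it is for Steiner tree.
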